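\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Mant}{\mathrm{Mant}}
\newcommand{\Red}{\mathrm{Red}}

\title[Endoscopic transfer and Fargues--Scholze parameters]{Endoscopic transfer, Fargues--Scholze parameters, and the averaging formula}
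\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split semisimple group over a $p$-adic field and $H$ a split elliptic endoscopic group. We prove that Langlands--Shelstad transfer carries a stable character of $H$ with supercuspidal Fargues--Scholze parameter $\phi$ to representations whose parameters are elementwise conjugate to $\eta\circ\phi$ on the whole Weil group. There is no condition on $p$ or on the type of $G$. We deduce the endoscopic averaging formula at supercuspidal parameters, with the Weil action given by the parameter of $H$. The proof realizes transfer by a correspondence between multiplicative Hitchin stacks on the Fargues--Fontaine curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cohomology of Rapoport--Zink spaces is expected to reflect the internal structure of $L$-packets. Generalizing a formula of Shin \cite{Shi}, Bertoloni Meli \cite{BM} made this precise. For an elliptic endoscopic datum $(H,s,\eta)$ and a parameter $\psi=\eta\circ\psi^H$, his averaging formula reads
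\begin{equation}\label{BMformula}
\sum_b\Mant_{G,b,\mu}\bigl(\Red_b(S\Theta_{\psi^H})\bigr)=\sum_{\pi\in\Pi_\psi}\sum_\rho\langle\pi,s\rangle\frac{\tr(s\mid V_\rho)}{\dim\rho}\,\pi\boxtimes[\rho\otimes|\cdot|^{-\langle\rho_G,\mu\rangle}],
\end{equation}
where $V_\rho$ is the $\rho$-isotypic part of $r_{-\mu}\circ\psi$. He derives it for unramified PEL data from Shimura and Igusa varieties, assuming the local and global Langlands correspondences and the existence of suitable globalizations.

Since the work of Fargues and Scholze \cite{FS}, one can ask for \eqref{BMformula} for any group. It then contains two assertions. The first is that an endoscopic transfer is a Hecke eigenvector on $\Bun_G$. This is accessible to the Lefschetz formula of Hansen--Kaletha--Weinstein \cite{HKW}; see also \cite{Fu} and \cite{KV}. The second is that the Weil group acts through the parameter attached to the \emph{endoscopic} group. This is a case of Haines's $Z$-transfer conjecture \cite{Hai}. It compares excursion operators on $\Bun_G$ and $\Bun_H$, and there is no map between these stacks. The goal of this paper is to make that comparison.

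Let $F/\Q_p$ be finite, with residue field $\mathbb F_q$. Let $G$ be a pinned split semisimple group over $F$ with maximal torus $T$. Let $s\in\wh T$ be such that $\wh H=Z_{\wh G}(s)^\circ$ is semisimple. Let $H$ be the split group dual to $\wh H$, and $\eta:\wh H\to\wh G$ the inclusion. If $G$ is adjoint, all elliptic endoscopic data have this form.

For a stable virtual character $\Theta$ of $H(F)$ and a basic $b\in B(G)$, put
\[
\Theta_b(\gamma)=e(G_b)\sum_{\gamma_H}\Delta_b(\gamma_H,\gamma)\,|D_H(\gamma_H)/D_G(\gamma)|\,\Theta(\gamma_H).
\]
Here $e(G_b)$ is the Kottwitz sign, $D_G$ and $D_H$ are the Weyl discriminants, and $\Delta_b$ is the transfer factor normalized by the pinning and by $b$, as in \cite[\S4.1]{BM}. This is a virtual character of $G_b(F)$ by \cite{Art} and the existence of transfer \cite{Wal,Ngo}. We write $\phi_\pi$ for the Fargues--Scholze parameter of $\pi$. A semisimple parameter is \emph{supercuspidal} if its centralizer is finite.

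\begin{theorem}\label{main}
Let $\Theta$ be a stable virtual character of $H(F)$ whose constituents all have the supercuspidal Fargues--Scholze parameter $\phi$. Let $b$ be basic and let $\pi$ be a constituent of $\Theta_b$. Then $\phi_\pi(w)$ is conjugate to $\eta\phi(w)$ in $\wh G$ for every $w\in W_F$. Equivalently, $V\circ\phi_\pi\cong V\circ\eta\phi$ for every representation $V$ of $\wh G$.
\end{theorem}

We do not require $\eta\phi$ to be supercuspidal here. When it is, we obtain the averaging formula. Let $T_V$ be the Hecke operator attached to $V$.

\begin{theorem}\label{averaging}
Assume in addition that $\eta\phi$ is supercuspidal, and fix $V\in\Rep(\wh G)$. For all but finitely many $\ell$, with $\ov\Q_\ell$-coefficients, we have
\[
T_V\Bigl(\sum_{b\ \mathrm{basic}}\Theta_b\Bigr)=\Bigl(\sum_{b\ \mathrm{basic}}\Theta_b\Bigr)\boxtimes\sum_\rho\frac{\tr(s\mid V_\rho)}{\dim\rho}\,[\rho]
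\]
in $\bigoplus_b\mathrm{Groth}(G_b(F)\times W_F)\otimes\ov\Q_\ell$, where $V_\rho$ is the $\rho$-isotypic part of $V\circ\eta\phi$.
\end{theorem}

The component at $b=1$ for $V=r_{-\mu}$ is \eqref{BMformula}. Indeed $\Red_b\Theta$ equals $e(G_b)\Theta_b$ for basic $b$, and vanishes for non-basic $b$ because $\Theta$ is supercuspidal. Also $T_V$ computes $\Mant_{G,b,\mu}$ up to the Tate twist and the sign $(-1)^{\langle2\rho_G,\mu\rangle}=e(G_b)$.

Earlier results in this direction compare $\phi_\pi$ with an independently constructed correspondence. For general linear groups and several families of classical groups this is done with Shimura varieties \cite{FS,HKW,Ham,BMHN,Pen,DHKZ}. For tame groups with $p$ prime to the order of the Weyl group, Cotner and Feng \cite{CF} compare $\phi_\pi$ with Kaletha's parameter on inertia, and in many cases on all of $W_F$. We use no other correspondence. Our theorems apply, for example, to wildly ramified parameters of $E_8$ at $p=2,3,5$, where neither Shimura varieties nor a classification of supercuspidal representations is available.

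\section*{Outline of the paper}

The trace of a Hecke operator is the cohomology of the stack of bundles with a meromorphic automorphism $\gamma$. This is a multiplicative Hitchin stack in the sense of Frenkel--Ng\^o \cite{FN}, placed on the Fargues--Fontaine curve. (Ordinary Higgs bundles on that curve are studied in \cite{Fon}.) When the legs are distinct the Weil group acts at each leg. When they collide and cancel one sees orbital integrals. Section 2 fixes the endoscopic data and Section 3 sets up this picture.

Where $\gamma$ is generically regular semisimple, the Hitchin stacks of $G$ and $H$ are related by a correspondence, as in the work of Ng\^o \cite{Ngo} and Yun \cite{Yun}. We construct it in Section 6. No decomposition theorem is available, so we extend its class from the generic locus by a dimension estimate, proved in the appendix.

The correspondence does not exist where $\gamma$ is singular. Section 5 shows that supercuspidal classes can be moved off that locus, compatibly with the Weil action, once one leg is very regular. This is a sheaf-theoretic analogue of the use of regular Iwahori functions in the trace formula \cite{Clo}. It rests on the construction of Arkhipov--Bezrukavnikov \cite{AB}.

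It remains to identify the correspondence with endoscopic transfer when the legs collide. Section 4 shows that any local functional is given by a covariant of $\wh H$, in the spirit of Xiao--Zhu \cite{XZ}. We evaluate the relevant covariant by localization at a finite subgroup of the split torus, using Smith theory as in \cite{TV,Fen}. Section 7 concludes by Cramer's rule.

\subsection*{Discussion of assumptions}

We do not prove Haines's conjecture in full. The groups are split and semisimple, $\phi$ is supercuspidal, and we obtain elementwise conjugacy rather than conjugacy. Splitness is used for Steinberg sections and transfer factors. Supercuspidality is used in \S4.2 and Section 5. Elementwise conjugacy, with the twist by $s$, is all that the averaging formula requires.

Virtual characters have coefficients in $\ov\Q$, and we fix $\sqrt q$. The Fargues--Scholze map to the Bernstein center is independent of $\ell$ \cite[Theorem 1.1]{Sch2}. This lets us work with \'etale sheaves over $\Lambda=\ov{\mathbb F}_\ell$ for large $\ell$, using the formalism of \cite{Sch1,GHW}. For a given $V$ the proof involves finitely many Schubert varieties, representations of $\wh G$ and $\wh H$, and equivariant maps, all chosen independently of $\ell$. We always take $\ell$ so large that these behave as in characteristic zero, that $\ell$ is banal for all basic inner forms of $G$ and $H$, and that the finitely many non-zero algebraic numbers which occur are units.

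\section{Endoscopic preparations}

Let $\Omega_H$ be the Weyl group of $H$. The roots of $H$ are the roots $\alpha$ of $G$ with $\alpha^\vee(s)=1$. Put $\zeta_G=(2\rho_G)(-1)\in Z(\wh G)$ and $\zeta_H=(2\rho_H)(-1)\in Z(\wh H)$.

\subsection{Steinberg sections}

Choose a split $z$-extension $G_1$ of $G$. Then choose a split $z$-extension $H_1$ of the corresponding endoscopic group of $G_1$. Let $T_1\subset H_1$ be the maximal torus, $Z_1=\ker(T_1\to T)$, and $\det:H_1\to\ms S$ the abelianization. Then $\mf c=T_1/\Omega_H$ is the product of $\ms S$ and an affine space. The map $T_1\to\mf c$ is \'etale where $D_H\neq0$, so the divisor of $D_G/D_H$ on $\mf c$ is twice a reduced divisor. A superscript $\circ$ on $\mf c$, $T_1$ or $H_1$ denotes the locus $D_G\neq0$.

The Steinberg sections of $H_1$ and $G_1$ give maps $\epsilon_H:\mf c\to H_1$ and $\epsilon_G:\mf c\to G$, defined over $\Q$, with values in regular elements. Over $\mf c^\circ$, their connected centralizers in $H$ and in $G$ are both the twist $J$ of $T$ by the cover $T_1^\circ\to\mf c^\circ$. Define a smooth affine variety
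\[
\ms Y=(H\times G\times\mf c^\circ)/J\longrightarrow H_1\times G,\qquad(h,g,a)\mapsto(h\epsilon_H(a)h^{-1},\,g\epsilon_G(a)g^{-1}).
\]
The map $\ms Y\to H_1^\circ$ is a $G$-torsor, and $\ms Y/H\to G^{\mathrm{rs}}\times\ms S$ is finite \'etale. For $t\in T_1^\circ$, the points above $(t,t)$ that induce the canonical identification $J=T$ form a $T$-torsor on $T_1^\circ$. It is trivial, and we fix a section $y_0$.

We also need a symmetry. A Coxeter element has no fixed vector. Hence, after an isogeny $Z_1'\to Z_1$, multiplication by $z\in Z_1'$ preserves both Steinberg slices up to conjugation by torus elements that depend homomorphically on $z$. So $Z_1'$ acts on $\ms Y$, commuting with $H\times G$. By Rosenlicht's lemma, $z\cdot y_0(t)$ and $y_0(zt)$ differ by an element of $T$ depending only on $z$.

\subsection{Transfer factors}

\begin{lemma}\label{factor}
If $a\in\mf c(F)$ and $\epsilon_G(a)$ is strongly regular, then
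\[
\Delta_1(\epsilon_H(a),\epsilon_G(a))=|D_G(a)/D_H(a)|^{1/2}.
\]
The same holds with both elements inverted.
\end{lemma}

\begin{proof}
Choose a totally imaginary number field with completion $F$ at a place $v_0$. Let $m_v(a)$ be the ratio of the two sides at $v$. It is locally constant in $a$. It equals $1$ if $a$ lifts to $T_1$ over the completion, in particular at infinite places. For global $a$ we have $\prod_vm_v(a)=1$ by \cite[Theorem 6.4.A]{LS}.

For almost all $v$ we have $m_v(a)=1$ for every integral $a$. Indeed, write $\epsilon_G(a)=\gamma_0\exp N$ for the topological Jordan decomposition. Unramified descent \cite{Hal,Wal} identifies $m_v(a)$ with the normalized transfer factor of $N$ on the Lie algebra of the centralizer of $\gamma_0$. The reduction of $\epsilon_G(a)$ is regular, so that of $N$ is regular nilpotent. Thus $N$ lies in the Kostant section of an integral pinning, where the factor is $1$ by \cite[Theorem 5.1]{Kot}.

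Now approximate a given point of $\mf c(F)$ by a global point. First choose its $\ms S$-coordinate. Let $S$ be a finite set of finite places containing $v_0$, outside which that coordinate is a unit and the previous paragraph applies. By strong approximation we may choose the affine coordinates integral outside $S$, close to the given ones at $v_0$, and so that $a$ lifts to $T_1$ at the other places of $S$. The product formula gives $m_{v_0}(a)=1$. The argument applies equally to the inverses.
\end{proof}

We call an element \emph{elliptic} if it is elliptic and strongly $G$-regular. Let $\gamma\in G_b(F)$ be elliptic, let $\gamma_H$ transfer to $\gamma$, and let $a\in\mf c(F)$ lift the class of $\gamma_H$. The pair $(\mc E_b,\gamma)$ is the twist of $(\mc E_1,\epsilon_G(a))$ by some $\lambda_a\in B(J_a)=X_*(J_a)_{\Gamma_F}$. By Lemma \ref{factor} and the formula $e(G_b)=\lambda_a(\zeta_G)$,
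\begin{equation}\label{transfer}
\Theta_b(\gamma)=\sum_{\gamma_H}|D_H(a)/D_G(a)|^{1/2}\,\lambda_a(\zeta_Gs)\,\Theta(\gamma_H).
\end{equation}
The sign in $B(J_a)=X_*(J_a)_{\Gamma_F}$ varies in the literature, and changing it replaces $s$ by $s^{-1}$. We use the sign fixed in Lemma \ref{localization}. By the last assertion of Lemma \ref{factor}, transfer commutes with $\gamma\mapsto\gamma^{-1}$. We therefore need not distinguish a character from its contragredient when we identify it with an orbital integral.

\section{Traces of Hecke operators}

In this section $\ms G$ is $G$ or $H$. Put $X=\Div^1$ and $I=\{1,\dots,n\}$. Let $X^\circ\subset X^I$ be the locus of distinct legs.

\subsection{Hitchin stacks}

Let $\mc S_V$ be the Satake sheaf of $V$. Let $\mc J_\mu$ be the extension by zero of $\Lambda[d](d/2)$ from the orbit $\Gr_\mu$, of dimension $d$. The stalks of $\mc S_V$ are those of the Witt vector Grassmannian, so they satisfy parity vanishing and are pure of Tate type (\cite[VI.6.7]{FS}, \cite{Zhu}). Consequently
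\begin{equation}\label{standard}
\begin{gathered}
\text{the fiber of }\mc J_\mu\to\mc S_{V_\mu}\text{ lies in }{}^pD^{\le-1},\\
\text{and is built from shifts of }\mc S_{V_\lambda}(k)\text{ with }k\geq1.
\end{gathered}
\end{equation}

Let $\mc M_{\ms G}\to X^I$ classify cycles of modifications
\[
\mc E_0\dashrightarrow\mc E_1\dashrightarrow\cdots\dashrightarrow\mc E_n=\mc E_0
\]
of $\ms G$-bundles, the $i$th at $x_i$. Write $\gamma$ for the composite. We always bound the modifications. The $G$-invariants of $\gamma$ give a map $\chi:\mc M_{\ms G}\to\mc A$. Here $\mc A\to X^I$ is the space of meromorphic maps from the curve to $G/\!\!/G$ with bounded poles at the legs; it is closed in a product of Banach--Colmez spaces. We use the same $\mc A$ for $G$ and $H$. Let $\mc A^\heartsuit\subset\mc A$ be the open locus where $D_G$ is not identically zero.

For spherical kernels $K_i$ built from shifts and twists of Satake sheaves, put
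\[
\mc K_{\ms G}(K_\bullet)=\chi_!(\boxtimes_iK_i),\qquad\mc H_{\ms G}(K_\bullet)=R^0(\mc A\to X^I)_!\,\mc K_{\ms G}(K_\bullet).
\]
By the K\"unneth formula \cite[V.4.2]{FS}, $\mc H_{\ms G}(K_\bullet)$ is $H^0$ of the categorical trace of the corresponding Hecke operator. The kernel of that operator is a Hecke transform of $\Delta_!\Lambda$ on $\Bun_{\ms G\times\ms G}$. So \cite[IX.2.3]{FS} shows that $\mc H_{\ms G}(K_\bullet)$ is the sheaf attached to a smooth representation of $W_F^I$. We use the same symbol for the representation.

For $K_i=\mc S_{V_i}$, fusion shows that the underlying space depends only on $V=\otimes V_i$, and we write $\mc H_{\ms G}(V)$. Each tensor factor carries an action of $W_F$. It also carries a \emph{rotation} $\sigma$. For the last factor this is obtained by starting the cycle at $\mc E_{n-1}$ and restoring the order of the legs by fusion. For any other factor, or group of factors, we first move it to the end. Thus $\sigma$ is an automorphism of the sheaf $\mc K_{\ms G}$ on $\mc A$.

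For $g=w$ or $g=\sigma w$, with $w\in W_F$, let $\tr(g\mid V)$ be the composite
\[
\mc H_{\ms G}(\one)\to\mc H_{\ms G}(V^*\otimes V)\xrightarrow{1\otimes g}\mc H_{\ms G}(V^*\otimes V)\to\mc H_{\ms G}(\one).
\]
The operator $\tr(w\mid V)$ is an excursion operator. By cyclicity of traces, $\tr(\sigma w\mid V)$ sends the class of a compact object $\mc F$ to the trace of $w$ on $T_V\mc F$.

\begin{lemma}\label{cramer}
Let $N=\dim V$ and let $\det:V^{\otimes N}\to\one$ be the determinant. Let $g_j$ denote $g$ acting on the $j$th factor. Then $\tr(g\mid V)\circ\det=\sum_j\det\circ\,g_j$ on $\mc H_{\ms G}(V^{\otimes N})$.
\end{lemma}

\begin{proof}
Create $V^*\otimes V$ and apply $g$ to the new copy of $V$. Then apply the identity
\[
\det(v_1,\dots,v_N)\langle v^*,v\rangle=\sum_j\det(v_1,\dots,v,\dots,v_N)\langle v^*,v_j\rangle,
\]
with $v$ in the $j$th place. The operator $g$ commutes with morphisms on the other factors. In the $j$th term the creation and the evaluation therefore cancel.
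\end{proof}

\subsection{Orbital integrals}

Fix a geometric point $x$ of the diagonal $X\subset X^I$. A point of $(G/\!\!/G)(F)$ gives a constant map, hence a point of $\mc A_x$.

\begin{lemma}\label{separated}
An elliptic point $a_0$ has an open neighborhood $\mc U\subset\mc A^\heartsuit$ over which $\mc M_{\ms G}\to\mc A$ has proper diagonal.
\end{lemma}

\begin{proof}
Remove a small disc around $x$ from the curve. For $a$ near $a_0$, the cameral cover of $a$ is isomorphic to that of $a_0$ on the complement. Constant field extensions remain connected there. So the monodromy of $a$ has no invariants in $X_*(T)$. It follows that $\gamma$ lies in no proper parabolic subgroup over the function field.

Embed $\ms G$ in $\mathrm{SL}_m$ and let $\ov{\ms G}$ be the closure of $\mathbb G_m\cdot\ms G$ in the matrices. Given $(\mc E,\gamma)$ and $(\mc E',\gamma')$, consider the non-zero maps $u$ between the associated vector bundles that lie in the twist of $\ov{\ms G}$ and intertwine $\gamma$ and $\gamma'$. Modulo $F^\times$ they form a proper space \cite[II.2.16]{FS}. The function $\det u$ lies in $F$. If it vanished, $u$ would be unstable for $\ms G$ at the generic point, and $\gamma$ would lie in Kempf's canonical parabolic subgroup. So $\det u\in F^\times$. The space of isomorphisms is therefore finite over this proper space.
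\end{proof}

Over $\mc U$ we thus have a map $\chi_!\to\chi_*$, and sections of $\mc K_{\ms G}$ give ordinary cohomology classes on $\mc M_{\ms G}$. In particular $f\in\mc H_{\ms G}(\one)$ gives a locally constant function $O(f,\gamma)$ of the elliptic elements $\gamma\in\ms G_b(F)$. For basic $b$, the open stratum gives a map from the cocenter of $\ms G_b(F)$ to $\mc H_{\ms G}(\one)$. On the cocenter, $O$ is the usual orbital integral.

\begin{lemma}\label{specialization}
Let $u,u'$ be sections of $R^0(\mc A^\heartsuit\to X^I)_*\mc K_G(\mc S_{V_\bullet})$ on an \'etale neighborhood of $x$. Suppose they agree on every geometric fiber over $X^\circ$. Then $O(\beta u,\gamma)=O(\beta u',\gamma)$ for every $\beta\in\Hom_{\wh G}(V,\one)$ and every elliptic $\gamma$.
\end{lemma}

\begin{proof}
Let $\gamma\in G_b(F)$ and take $\mc U$ as above. Let $\mc M^b$ be the space of points of $\mc M_G|_{\mc U}$ with an identification $\mc E_0=\mc E_b$. It is open in a $G_b(F)$-torsor over an open subset of the convolution Grassmannian. Cup product and a Haar measure pair ordinary classes in $\mc S_V$ with the sheaf $R^0(\mc M^b\to X^I)_!\mathbb D\mc S_V$, where $\mathbb D$ is relative duality on the Grassmannian.

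The transpose of $\beta$ and a test function supported near $\gamma$ define an element of the stalk of that sheaf at $x$. Extend it to a neighborhood. Its pairing with $u-u'$ is a locally constant function that vanishes over the dense set $X^\circ$. At $x$ this pairing is the integral of the test function against $O(\beta u-\beta u',\cdot)$.
\end{proof}

Fix a faithful representation $V_0$ of $\wh G$ and a Frobenius lift $\Fr$. Call $f\in\mc H_G(\one)$ \emph{finite} if it lies in a finite-dimensional subspace stable under all $\tr(\Fr^k\mid V_0)$ with $1\le k\le\dim V_0$.

\begin{lemma}\label{finite}
If $f$ is finite and $O(f,\gamma)=0$ for all elliptic $\gamma$, then $f=0$.
\end{lemma}

\begin{proof}
Let $M$ be an inner form of a proper Levi subgroup of $G$. A non-trivial cocharacter of $Z(\wh M)$ grades both $V_0$ and the cocenter of $M(F)$. Let $m$ be the dimension of the positive part $V_0^{>0}$. The operator $\tr(\Fr\mid\wedge^mV_0)$ is a polynomial in the operators above. Its component of highest degree is $\det(\Fr\mid V_0^{>0})$, which is invertible and of positive degree. So the cocenter of $M(F)$ has no non-zero finite element.

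Traces are additive in semiorthogonal decompositions. Hence $\mc H_G(\one)$ is filtered by $B(G)$, with graded pieces the cocenters of the $G_b(F)$. Excursion operators are compatible with this filtration and with parabolic descent (\cite[IX.7.2, IX.7.3]{FS}, \cite[\S4]{DHKM}). By the first paragraph, $f$ lies in the sum of the basic cocenters and has no constant terms. All its regular semisimple orbital integrals therefore vanish. For almost all $\ell$ these separate the cocenter \cite{VW}.
\end{proof}

\section{Local functionals and supercuspidal classes}

\subsection{Local functionals}

We work with loop groups at the point $x$. Let $K$ be a spherical kernel for $H$, and $Y\subset\Gr_H$ a finite union of Schubert varieties. Let $E_Y(K)$ be the complex on $L^+H_1^\circ$ obtained by pushing forward $K(g^{-1}\gamma g)$ from the space of pairs $(\gamma,g)\in L^+H_1^\circ\times Y$. Write $E(K)$ for the pro-system over $Y$.

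\begin{definition}
A \emph{local functional} on $K$ is an element of $\varinjlim_Y\Hom(E_Y(K),\Lambda)$.
\end{definition}

Let $\gamma$ be an elliptic automorphism of an $H$-bundle $\mc E$, lifted to $H_1$, and let $h\in\mc H_H(K)$. By Lemma \ref{separated} we may pull $h$ back to the space of modifications of $\mc E$ at $x$. This gives a class $h_\gamma$ in the stalk of $E(K)$, on which local functionals can be evaluated. The same definitions apply to $G$.

A morphism $\varphi:V_\nu\otimes V\to V_\nu$ in $\Rep(\wh H)$ gives a local functional
\[
\tau_\varphi:E(\mc S_V)\to E(\mc S_{V_\nu^*\otimes V_\nu\otimes V})\xrightarrow{\varphi}E(\mc S_{V_\nu^*\otimes V_\nu})\xrightarrow{\mathrm{ev}\circ\sigma}E(\mc S_\one)\to\Lambda,
\]
where the last map is evaluation at the base point. It also gives an equivariant function $\wh H\to V^*$, namely $\varphi(\theta)(v)=\tr(\theta\circ\varphi(-\otimes v))$. A finite sum of such $\varphi$ is called a \emph{covariant}. By Peter--Weyl, a covariant is determined by its values on $\wh T\times V^{\wh T}$.

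Let $A\subset T(\ov F)$ be generated by a strongly $G$-regular element of order $\ell$. For $t\in L^+T_1^\circ$, the group $A$ acts on $E(K)_t$. We write $\wh{\mathrm H}^0$ for Tate cohomology with respect to $A$.

\begin{lemma}\label{localization}
There is a natural identification
\[
\wh{\mathrm H}^0(E(\mc S_V)_t)=\mathrm{Maps}(X_*(T),V^{\wh T}).
\]
Let $\theta\otimes v$ denote the map $\lambda\mapsto\lambda(\theta)v$, for $\theta\in\wh T$. If $v$ has weight $\omega$ in some tensor factor, then rotation of that factor multiplies $\theta\otimes v$ by $\omega(\zeta_H\theta)$. In particular
\[
\tau_\varphi(\theta\otimes v)=\varphi(\zeta_H\theta)(v).
\]
The same holds for $G$, with $\zeta_G$ in place of $\zeta_H$.
\end{lemma}

\begin{proof}
The fixed locus of $A$ is $\Gr_T=X_*(T)$. Its complement has a free action and so contributes nothing to Tate cohomology \cite{Fen}. The same fact, applied to a semi-infinite orbit, identifies the Tate cohomology of a stalk of $\mc S_V$ with that of the hyperbolic stalk. The latter is a weight space of $V$. These identifications respect convolution.

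Rotation moves the starting point of an $A$-fixed cycle of lattices by $\omega$. We choose the sign of $\Gr_T=X_*(T)$, in the same way for $G$ and $H$, so that this multiplies $\theta\otimes v$ by $\omega(\theta)$. Rotation also interchanges two classes of degrees $\pm\langle2\rho_H,\omega\rangle$, whereas the Satake commutativity constraint acts on weight spaces without sign. This gives the factor $\omega(\zeta_H)$.
\end{proof}

\begin{proposition}\label{covariant}
Let $K=\mc J_{\mu_1}*\cdots*\mc J_{\mu_n}$ and $V=\otimes V_{\mu_i}$. Every local functional on $K$ is the composite of $E(K)\to E(\mc S_V)$ with $\tau_\varphi$ for some covariant $\varphi$. If the functional is $A$-equivariant, the equality holds $A$-equivariantly.
\end{proposition}

\begin{proof}
Take $Y$ stable under $\nu\mapsto\nu^*$, and replace $L^+H_1$ by a large finite-dimensional quotient. We filter $E_Y(K)$ by the orbits $\Gr_\nu\subset Y$. By Poincar\'e duality, $R\Hom$ from a graded piece to $\Lambda$ is a shift of the dual of $R\Gamma_c(L^+H_1^\circ\times\Gr_\nu,K(g^{-1}\gamma g))$.

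The map $(\gamma,g)\mapsto(g,\gamma g)$ to $\Gr_\nu\times\Gr_\nu$ is smooth. Each fiber is an iterated affine bundle over the intersection of $H_1^\circ$ with a coset of a parabolic subgroup. This intersection is non-empty, since a regular semisimple element moves some Borel subgroup into any prescribed relative position. So the fibers are connected.

By \eqref{standard} and the exactness of convolution, $\mc J_\nu*K$ lies in ${}^pD^{\le0}$, with ${}^pH^0=\mc S_{V_\nu\otimes V}$. Hence $R\Gamma_c(\Gr_\nu\times\Gr_\nu,K)$ lies in degrees at most $2\dim\Gr_\nu$. In that degree its dimension is the multiplicity of $V_\nu$ in $V_\nu\otimes V$. Therefore $R\Hom(E_Y(K),\Lambda)$ has no negative cohomology, and
\[
\dim\Hom(E_Y(K),\Lambda)\le\sum_{\Gr_\nu\subset Y}\dim\Hom_{\wh H}(V_\nu\otimes V,V_\nu).
\]

The same estimate, applied to the cone of $K\to\mc S_V$, shows that functionals on $\mc S_V$ inject into those on $K$. The absence of negative cohomology shows that equivariant functionals inject into all functionals. The $\tau_\varphi$ counted on the right factor through $E_Y$, and they are linearly independent by Lemma \ref{localization}. So they span.
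\end{proof}

\subsection{Supercuspidal classes}

Let $\Theta=\sum c_\pi\pi$ and $\phi$ be as in Theorem \ref{main}, reduced modulo $\ell$. Both $\phi(W_F)$ and the centralizer $S_\phi$ are finite. For large $\ell$, the stack $[*/S_\phi]$ is a component of the stack of parameters. As in \cite[X.2]{FS}, the Hecke action on the corresponding summand of $D(\Bun_H,\Lambda)$ factors through $\Rep(S_\phi)$. That summand consists of cuspidal representations on basic strata, and these are projective since $\ell$ is banal.

The Hecke translates of the constituents of $\Theta$ therefore generate a Hecke-stable summand $\mc C$ which is a finite product of copies of $D(\Lambda)$. The trace of $T_V$ on $\mc C$ is $\bigoplus_\pi R\Hom(\pi,T_V\pi)$. It is finite-dimensional, and $W_F^I$ acts through $\phi(W_F)^I$. It is concentrated in degree $0$. Indeed a summand $\pi[k]$ of $T_V\pi$ gives a summand $\pi[mk]$ of $T_{V^{\otimes m}}\pi$ for every $m$, while $S_\phi$ has only finitely many irreducible representations.

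\begin{lemma}\label{classes}
Let $z\in Z(\wh H)$. There are maps $\cl:V\to\mc H_H(V)$ into the trace on $\mc C$, natural in $V$, under which $w$ and $\sigma$ act on each factor by $\phi(w)$ and $z$. There is a constant $C_0\neq0$ with the following property. If $\gamma$ is the twist of an elliptic $\gamma_H\in H(F)$ by $\lambda\in B(T_{\gamma_H})$, then
\[
\tau_\varphi(\cl(v)_\gamma)=C_0\,\varphi(z)(v)\,\lambda(\zeta_Hz)\,\Theta(\gamma_H).
\]
\end{lemma}

\begin{proof}
Let $\mc F_\pi$ be the result of applying the regular representation of $S_\phi$ to $\pi$. It is a Hecke eigensheaf: there are monoidal isomorphisms $T_V\mc F_\pi\cong(V\circ\phi)\otimes\mc F_\pi$. The element $z$ is a character of $\pi_0(\Bun_H)$, and so gives an automorphism of $\mc F_\pi$. Let $\cl(v)$ be the sum, with coefficients $c_\pi$, of the traces of $v\otimes z:\mc F_\pi\to T_V\mc F_\pi$. With the appropriate sign in the definition of this automorphism, the first assertion is cyclicity of the trace. It reduces the second assertion to the computation of $O(\cl(1),\gamma)$.

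By Lemma \ref{localization} with $V=\one$, the operator $\tr(\sigma\mid V')$ acts on the function $\lambda\mapsto\lambda(\theta)$ on the finite group $B(T_{\gamma_H})$ by the scalar $\tr(\zeta_H\theta\mid V')$. (This is the formula of \cite{HKW}.) It acts on $\cl(1)$ by $\tr(z\mid V')$. As $z$ is central, $O(\cl(1),\cdot)$ is a multiple of $\lambda\mapsto\lambda(\zeta_Hz)$.

The value at $\lambda=0$ does not depend on $z$, so take $z=1$. Then $\cl(1)$ is $|S_\phi|$ times the projection of $\sum c_\pi[\pi]$ to the eigenspace on which every $T_{V'}$ acts by $\dim V'$. By stability, the orbital integrals of $\sum c_\pi[\pi]$ equal $\Theta(\gamma_H)$ on the kernel of $B(T_{\gamma_H})\to\pi_1(H)$ and vanish elsewhere. Projecting gives $C_0=|S_\phi|/|\pi_1(H)|$.
\end{proof}

From now on we take $z=\zeta_H\zeta_Gs$.

\section{Lifting to the regular locus}

Fix $H$-dominant coweights $\mu_1,\dots,\mu_n$ that are regular for $G$. Let $V^H_i$ and $V_i$ be the irreducible representations of $\wh H$ and $\wh G$ with extremal weight $\mu_i$. Put $V^H=\otimes V_i^H$ and $V=\otimes V_i$. Abbreviate
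\[
\mc K_H=\mc K_H(\mc J_{\mu_\bullet}),\qquad\mc K_G=\mc K_G(\mc S_{V_\bullet}).
\]
A coweight is \emph{very regular} if its pairing with every root of $G$ exceeds in absolute value a constant. The constant depends only on $G$ and $H$, and is determined by the following proof.

\begin{proposition}\label{lifting}
Suppose that $\mu_1$ is very regular. There is a local system $\mc L$ of finite rank on $X^\circ$ and a map
\[
\mc L\to R^0(\mc A^\heartsuit\to X^\circ)_!\,\mc K_H
\]
such that the image of $\mc L$ in $\mc H_H(V^H)$ contains $\cl(V^H)$.
\end{proposition}

\begin{proof}
In this proof all loop groups are those of $H$ at the leg $x_1$, with uniformizer $\xi$. Let $\mc B$ be the flag variety of $\wh H$.

\emph{Step 1.} We recall the construction of \cite{AB}; see \cite{ALWY} for mixed characteristic. Let $\Iw\subset L^+H$ be an Iwahori subgroup, and $\delta$ the skyscraper on $\Iw\backslash\Gr_H$. The Wakimoto sheaves $\mc W_\lambda$ on $\Iw\backslash LH/\Iw$ are invertible and multiplicative in $\lambda$. For dominant $\lambda$, $\mc W_\lambda$ is the standard perverse sheaf on $\Iw\,\xi^\lambda\Iw$, and $\mc W_\lambda*\delta$ is the standard perverse sheaf on the open $\Iw$-orbit of $\Gr_\lambda$. This gives a map $\mc W_\lambda*\delta\to\delta*\mc S_{V_\lambda}$.

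These maps satisfy the Pl\"ucker relations, because a map out of a standard sheaf is determined on its orbit. Thus
\[
\ms P(V'\otimes\mc O(-\lambda))=\mc W_\lambda*\delta*\mc S_{V'}
\]
is a $\Rep(\wh H)$-linear functor on equivariant bundles of this form on $\mc B$. It sends $\mc O(-\lambda)\to V_\lambda\otimes\mc O$ to the map just defined.

For $\lambda$ sufficiently dominant, the orbits of $\xi^{-\lambda}\Iw\,\xi^\lambda$ cut the support of $\mc S_{V'}$ into its semi-infinite strata. So $\ms P(V'\otimes\mc O(-\lambda))$ is filtered by the perverse sheaves $V'_\omega\otimes(\mc W_{\lambda+\omega}*\delta)$. On multiplicity spaces, $\ms P$ is the fiber functor at the base point of $\mc B$. Since $\mc W_\lambda$ is invertible, two things follow. The values of $\ms P$ have no negative Ext groups, so $\ms P$ extends to bounded complexes. And $\ms P$ kills acyclic complexes.

\emph{Step 2.} Write $L$ and $R$ for the left and right adjoints of a kernel. For bundles $\mc E,\mc F$ as above, put
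\[
\Xi(\mc E\boxtimes\mc F)=\ms P(\mc E)*\ms P(\mc F^\vee)^R\in D(\Iw\backslash LH/\Iw).
\]
By $\Rep(\wh H)$-linearity this is a functor on the $\wh H$-equivariant bundles $V'\otimes\mc O(\lambda,\lambda')$ on $\mc B\times\mc B$. By adjunction,
\[
R\Hom\bigl(\Xi(\mc E\boxtimes\mc F),\Xi(\mc E'\boxtimes\mc F')\bigr)=R\Hom\bigl(\ms P(\mc E')^L*\ms P(\mc E),\ \ms P(\mc F'^\vee)^R*\ms P(\mc F^\vee)\bigr).
\]
Test the two spherical kernels on the right against Satake sheaves. Step 1 shows that the first lies in ${}^pD^{\le0}$ and the second in ${}^pD^{\geq0}$. So there are again no negative Ext groups, and $\Xi$ extends uniquely to bounded complexes.

The acyclic complexes are generated, as a thick subcategory, by twists of Koszul complexes pulled back from either factor, as in \cite{AB}. These are killed by Step 1. Hence $\Xi$ descends to $D^b\mathrm{Coh}^{\wh H}(\mc B\times\mc B)$.

\emph{Step 3.} Let $\mc O_\Delta^\vee$ be the derived dual of the structure sheaf of the diagonal. Its twists by $\mc O(-\mu_1,0)$ and by $\mc O(0,-\mu_1)$ are isomorphic. Therefore
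\[
K_0:=\mc W_{\mu_1}*\Xi(\mc O_\Delta^\vee)\cong\Xi(\mc O_\Delta^\vee)*\mc W_{\mu_1}.
\]
An element of the affine Weyl group in the support of $K_0$ is thus of the form $\xi^{\mu_1}w_1=w_2\xi^{\mu_1}$, with $w_1,w_2$ in a fixed finite set. Its finite part moves $\mu_1$ by a bounded amount, and so is trivial. It is therefore a translation $\xi^\lambda$ with $\lambda$ close to $\mu_1$. Every element of $\Iw\,\xi^\lambda\Iw$ has Newton point $\lambda$, which is $G$-regular. So $D_G\neq0$ on the support of $K_0$.

\emph{Step 4.} Fix a regular dominant coweight $\varrho$. The diagonal is the zero scheme of the natural section
\begin{equation}\label{section}
\mc O\to(V_\varrho^{\otimes2}/V_{2\varrho})\otimes\mc O(\varrho,\varrho).
\end{equation}
Continue its dual to a resolution of $\mc O_\Delta$ by sums of bundles as above. Truncate beyond degree $2\dim\mc B$, dualize, and twist by $\mc O(-\mu_1,0)$. We obtain a complex $Q^\bullet=(Q^0\to Q^1\to\cdots)$. The map $Q^\bullet\to Q^0$ factors through $\mc O_\Delta^\vee(-\mu_1,0)$, because equivariant Ext groups vanish above degree $2\dim\mc B$.

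Over $X^\circ$ we may form traces with an Iwahori kernel at $x_1$ and the kernels $\mc J_{\mu_i}$ at the other legs. Consider the kernel $\Xi(V'\otimes\mc O(-\lambda,-\lambda'))$ with $\lambda+\lambda'$ regular dominant. Rotating the cycle identifies the resulting sheaf on $\mc A$ with that of the spherical kernel $\delta^R*\mc W_{\lambda+\lambda'}*\delta*\mc S_{V'}$. This kernel is $\mc J_{\lambda+\lambda'}*\mc S_{V'}$ up to a fixed shift and twist, which we remove. In particular $Q^0$ gives $\mc K_H$. By Step 3, the map from the trace of $\Xi(Q^\bullet)$ to the trace of $\Xi(Q^0)$ factors through the compactly supported cohomology of $\mc K_H$ on $\mc A^\heartsuit$.

\emph{Step 5.} Each $\Xi(\mc E\boxtimes\mc F)$ acts through $D(\Bun_H)$. Inserting the projector onto $\mc C$ cuts out a direct summand of its global kernel. There are no morphisms of any degree between such a summand and the complement of another. This follows from the adjunction in Step 2, since spherical kernels commute with the projector. So the kernel of $\Xi(Q^\bullet)$ has a canonical $\mc C$-part. Let $\mc L$ be $H^0$ of its trace.

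This trace is computed by a spectral sequence whose first page consists of finite-dimensional representations of $W_F^I$. Hence $\mc L$ is a local system of finite rank. The complement of $X^\circ$ in the smooth space $X^I$ has positive codimension, so all differentials are $W_F^I$-equivariant.

Call \emph{pure} the generalized eigenspace on which $\Fr$, at each leg, has eigenvalues of order dividing $|\phi(W_F)|$. By \eqref{standard} and \S4.2, the pure part of the first page lies in a single row. It is obtained by replacing each $\mc J_\lambda$ by $\mc S_{V_\lambda}$. So $\cl(v)$ lifts to $\mc L$ as soon as the first differential kills it.

That differential is induced by a map $V_{\mu_1}\to V_\varrho\otimes V_{\mu_1-2\varrho}\otimes V_\varrho$, followed by the rotation of one factor $V_\varrho$ and the projection in \eqref{section}. By Lemma \ref{classes}, rotation acts on $\cl$ as a scalar times the permutation of factors. The image of $V_{\mu_1}$ is the Cartan component, which lies in $V_{\mu_1-2\varrho}\otimes V_{2\varrho}$. The projection kills it.
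\end{proof}

\section{The endoscopic correspondence}

We keep the notation of Section 5. We assume given lifts of the $\mu_i$ to $X_*(T_1)$, and elements $\nu_i\in\Omega_H\mu_i$ with $\sum\nu_i=0$. Let $n_{G,i}$ and $n_{H,i}$ be the dimensions of the orbits of $\mu_i$ in $\Gr_G$ and $\Gr_H$. Let $n_G$ and $n_H$ be their sums over $i$, and put $2r=n_G-n_H$.

\subsection{The local correspondence}

Consider legs $x_i$ and an effective divisor $\mf d$ of degree $n_G$. Let $B^+$ be the completion of the curve along $\mf d+\sum x_i$, let $\xi$ be an equation of that divisor, and put $B=B^+[1/\xi]$. We impose the condition
\begin{equation}\label{divisor}
\mathrm{div}\,D_G(\gamma)=\mf d-\sum n_{G,i}\,x_i.
\end{equation}

Let $\mc N_H$ classify $(x_i,\mf d)$, a cycle of $H$-bundles on $B^+$ of exact types $\mu_i$ satisfying \eqref{divisor}, and a lift of $\gamma$ to $H_1$ whose determinant has divisor $\sum\mu_ix_i$. On $\mc N_H$ we have $\mf d=\mf d_H+2\mf r$ for effective divisors of degrees $n_H$ and $r$.

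Since $\mu_i$ is regular, $\ov{\Gr}_{G,\mu_i}$ has an $L^+G$-equivariant Bott--Samelson resolution which is an isomorphism over the open orbit. By parity, the direct image of its normalized constant sheaf has $\mc S_{V_i}$ as a summand. Let $\mc N_G$ classify $(x_i,\mf d)$, a cycle of $G$-bundles on $B^+$ lifted to these resolutions and satisfying \eqref{divisor}, and an element $d\in\ms S(B)$ with divisor $\sum\mu_ix_i$.

Let $\mc Z$ classify a point of each, with the same $(x_i,\mf d)$ and with $d=\det\gamma_H$, together with a section $y$ over $B$ of the twist of $\ms Y$ lying above $(\gamma_H,\gamma_G)$. We bound the poles of $y$ by a large constant, using an equivariant embedding of $\ms Y$ in a vector space. We obtain
\[
\mc N_H\xleftarrow{\ \ms p\ }\mc Z\xrightarrow{\ \ms q\ }\mc N_G.
\]

\begin{lemma}\label{geometry}
\begin{enumerate}
\item The map $\ms p$ is proper.
\item Trivialize the $G$-bundle $\mc E_0$. Let $\mc N_{G,N}$ be the quotient of the resulting space by right translation of $(\gamma,d)$ by elements congruent to $1$ modulo $\xi^N$. For large $N$, the map $\ms q$ is pulled back from a finite-dimensional partially proper space $\mc Z_N\to\mc N_{G,N}$.
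\item The space $\mc N_{G,N}$ is cohomologically smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A point of $\mc N_H$ gives a $G$-torsor on $B$, by pullback of $\ms Y\to H_1^\circ$. The map $\ms p$ classifies a bounded lattice in this torsor, and then a point in a closed subspace of a convolution variety. Embed $G$ in $\mathrm{GL}_m$. Lattices in the torsor are closed among lattices in the associated projective $B$-module, since $\mathrm{GL}_m/G$ is affine. Write that module as the image of an idempotent on a free module. The bounded lattices stable under the idempotent form a proper cover of the base. Over this cover the module has a lattice, and the claim is the ind-properness of the affine Grassmannian.

(2) The map $\ms Y\to G\times\ms S$ is a smooth map of affine varieties, and $y$ has bounded poles. Let $(\gamma',d')$ be very close to $(\gamma,d)$. Newton's method lifts it to a point $y'$ close to $y$. Since $\ms Y/H\to G\times\ms S$ is \'etale, $y'$ is unique up to a small element of $L^+H$. This identifies the two fibers of $\ms q$ canonically.

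(3) Write $\gamma$ as a word in elements of $G(B^+)$, rank one subgroups, and local equations of the $x_i$, and treat $d$ similarly. This gives smooth charts of $\mc N_{G,N}$ of the form
\[
\{(x_i,\mf d,f):P(f)\text{ has divisor }\mf d\text{ in }B^+\},
\]
where $P$ is a polynomial and $f$ is a tuple in $B^+/\xi^M$. The tuple $f$ is free apart from open conditions and the vanishing of the local equations at the $x_i$.

Now let $f$ run over global sections of a very positive line bundle, trivialized near $\mf d+\sum x_i$. This replaces the chart by a torsor under a positive Banach--Colmez space. On the new chart $\mf d$ is an open and closed part of the global divisor of $P(f)$. So the chart is \'etale over the smooth space of all $(x_i,f)$.
\end{proof}

\begin{definition}
A geometric point of $\mc Z$ is \emph{generic} if $\mf d_H+\mf r+\sum x_i$ is reduced and the following hold in suitable trivializations.
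\begin{itemize}
\item Near each point of $\mf d$ we have $y=(1,1,a)$.
\item Near $x_i$ we have $y=y_0(t)$, with $t$ of valuation $\mu_i$.
\end{itemize}
Let $\mc Z^\circ$ be the generic locus. Let $\ov{\mc Z}\subset\mc Z$ be its closure, formed in $\mc Z_N$.
\end{definition}

We describe $\mc Z^\circ$. At a point of $\mf d$ only one pair of roots degenerates, so the description is a computation in semisimple rank one. Fix the $H$-data. At a leg or a point of $\mf d_H$, the possible $G$-lattices form a discrete set, and we have selected one of them. At a point of $\mf r$ they form infinite chains of projective lines, and we have selected the open torus orbit in one line. In particular $\mc Z^\circ$ is open in $\mc Z$.

Conversely, given the $G$-data, the lift $a$ is an \'etale choice and it determines the $H$-lattice. So
\[
\mc Z^\circ\to\mc N_G\times_{\Div^{n_G}}(\Div^{n_H}\times\Div^r)
\]
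is \'etale. The map $\mc N_G\to\Div^{n_G}$ is smooth along the image, because $D_G$ is a submersion at the relevant regular elements.

For a divisor $\mf e$, let $\ms o_{\mf e}$ be the top compactly supported cohomology of the space of functions on $\mf e$. It is the product of the twists $\Lambda(-1)$ at the points of $\mf e$, and it is the inverse of the orientation sheaf of the space of divisors. We obtain on $\mc Z^\circ$ an isomorphism
\begin{equation}\label{class}
\ms o_{\mf r}\to\ms q^!\Lambda[2r].
\end{equation}

\begin{proposition}\label{extension}
The map \eqref{class} extends uniquely to $\ov{\mc Z}$, where $\ms q$ now denotes the map $\ov{\mc Z}\to\mc N_G$.
\end{proposition}

\begin{proof}
Work at level $N$, and let $m=\dim\mc Z_N^\circ$. By Lemma \ref{geometry}(3), $\ms q^!\Lambda$ is the dualizing complex of $\ov{\mc Z}_N$ up to an invertible object. The map \eqref{class} is a twisted section of its cohomology sheaf in degree $-2m$.

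By Proposition \ref{boundary}, the boundary $\partial=\ov{\mc Z}_N\setminus\mc Z_N^\circ$ has transcendence dimension at most $m-1$. It is partially proper and locally spatial. So its cohomology with compact supports has amplitude at most $2m-2$ \cite[21.11, 21.16, and the proof of 22.11]{Sch1}, and its dualizing complex lies in degrees at least $2-2m$. The section therefore extends uniquely. Uniqueness makes the extension $L^+G$-equivariant.
\end{proof}

\subsection{The global correspondence}

Let $d$ be a global meromorphic map to $\ms S$ with divisor $\sum\mu_ix_i$. Such $d$ form an $\ms S(F)$-torsor over $X^I$, and we first work over this torsor. Let $\mc M_{H,d}$ classify points of $\mc M_H|_{\mc A^\heartsuit}$ of exact types $\mu_i$, with a lift of $\gamma$ to $H_1$ of determinant $d$. Forgetting the lift is finite \'etale. Let $\widetilde{\mc M}_G$ be $\mc M_G|_{\mc A^\heartsuit}$ with the modifications lifted to the resolutions. Condition \eqref{divisor} determines $\mf d$, so these stacks map to $\mc N_H$ and $\mc N_G$. Put
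\[
\mc Z^{\mathrm{gl}}=\mc M_{H,d}\times_{\mc N_H}\ov{\mc Z}.
\]
It is proper over $\mc M_{H,d}$. Away from $\mf d+\sum x_i$, the torsor $\ms Y\to H_1^\circ$ turns an $H$-bundle with automorphism into a $G$-bundle with automorphism. Beauville--Laszlo gluing then gives a map
\begin{equation}\label{open}
\mc Z^{\mathrm{gl}}\to\widetilde{\mc M}_G\times_{\mc N_G}\ov{\mc Z}.
\end{equation}

\begin{lemma}
The map \eqref{open} is an open immersion.
\end{lemma}

\begin{proof}
Pulling back $\ms Y/H$, a point of the target gives a finite \'etale cover of the punctured curve with a section over $B$. It comes from the source if and only if this section extends, and the extension is then unique. Finite \'etale covers of the punctured henselization and of the punctured completion agree \cite[\S5.4]{GR}. So the section converges on a punctured analytic neighborhood of $\mf d+\sum x_i$. The complement of a smaller neighborhood is quasicompact over the base. A section on one fiber of it spreads to the nearby fibers, compatibly on the overlap.
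\end{proof}

It remains to trivialize the twist. Let $u$ be a section of a positive line bundle, with divisor $\mf e$. Restriction to $\mf e$ is a surjection from the Banach--Colmez space of the line bundle, with kernel $Fu$. Integrate along the kernel, giving $\mc O_Fu$ volume one. This turns a fixed top class of the Banach--Colmez space into a generator of $\ms o_{\mf e}$. Replacing $u$ by $cu$ multiplies the generator by $|c|^{-1}$.

Hence a meromorphic function with divisor $\mf e-\mf e'$ induces an isomorphism $\ms o_{\mf e'}\cong\ms o_{\mf e}$, and a constant $c$ induces $|c|^{-1}$. These isomorphisms come from isomorphisms of $\Z$-torsors under $1\mapsto q$, so $\sqrt q$ gives them canonical square roots. The function $D_G/D_H$ thus gives
\begin{equation}\label{twist}
\bigotimes_i\Lambda\bigl((n_{H,i}-n_{G,i})/2\bigr)_{x_i}\cong\ms o_{\mf r}.
\end{equation}
At a constant point $a$ over the diagonal, \eqref{twist} is $|D_H(a)/D_G(a)|^{1/2}$ times the tautological isomorphism.

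Now pull back along $\ms p$, push forward along $\ms q$ using Proposition \ref{extension} and \eqref{twist}, and project from the resolutions to the $\mc S_{V_i}$. We obtain a map $Z_d:\mc K_H\to\mc K_G$ on $\mc A^\heartsuit$. By the symmetry in \S2.1, it depends only on the class of $d$ modulo the image of $Z_1'(F)$, which has finite index in $\ms S(F)$. Let $Z$ be the sum over these classes. On the cohomology sheaves of $\mc A^\heartsuit\to X^I$, with or without supports, $Z$ is defined over $X^I$.

\subsection{Restriction to the diagonal}

Let $v^H\in V^H$ and $v\in V$ be tensor products of non-zero vectors of weights $\nu_i$. For $I'\subset I$, possibly empty, let $\sigma_{I'}$ be the rotation of the factors in $I'$ and put $\nu_{I'}=\sum_{i\in I'}\nu_i$.

\begin{proposition}\label{diagonal}
There is a constant $C\in\Lambda^\times$ with the following property. Let $h\in\mc H_H(\mc J_{\mu_\bullet})$ have image $e\cdot\cl(v^H)$ in $\mc H_H(V^H)$, with $e\in\Lambda$. Then for every $\beta\in\Hom_{\wh G}(V,\one)$, every $I'$, and every elliptic $\gamma\in G_b(F)$,
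\[
O(\beta\,\sigma_{I'}Zh,\gamma)=C\,e\,\beta(v)\,\nu_{I'}(s)\,\Theta_b(\gamma).
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Put all legs at $x$, and let $\gamma_1\in L^+H_1^\circ$. Then $\mf d=n_Gx$. The torsor $\ms Y$ attaches to $\gamma_1$ a $G$-lattice with an automorphism without pole. Restricting $\ov{\mc Z}$ to the modifications of these two lattices gives a map
\[
Z^{\mathrm{loc}}:E(\mc J_{\mu_1}*\cdots*\mc J_{\mu_n})\to E(\mc S_V),
\]
where we use the tautological trivialization of the twist. Compose it with $\beta\sigma_{I'}$ and with evaluation at the base point. The result is a local functional, because $y$ is bounded. By Proposition \ref{covariant} it equals $\tau_\varphi$ for a covariant $\varphi$ of $\wh H$.

Let $a\in\mf c(F)$ run over the lifts of $\gamma$ with $\det a$ in our set of representatives. Each stable class $\gamma_H$ has the same number of such lifts. Each $a$ gives an $H$-bundle with automorphism $\gamma_a$, namely the twist of $\epsilon_H(a)$ by $\lambda_a$. By base change and \eqref{twist},
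\[
O(\beta\sigma_{I'}Zh,\gamma)=\sum_a|D_H(a)/D_G(a)|^{1/2}\,\tau_\varphi(h_{\gamma_a}).
\]
By Lemma \ref{classes} and \eqref{transfer}, this is a non-zero constant times $e\,\varphi(z)(v^H)\,\Theta_b(\gamma)$.

We will show that on Tate cohomology at a suitable $t_0\in T_1^\circ(F)$,
\begin{equation}\label{euler}
Z^{\mathrm{loc}}(\theta\otimes v^H)=c\,\lambda_0(\theta)\prod_{j=1}^r\bigl(1-\alpha_j^\vee(\theta)\bigr)\cdot\theta\otimes v.
\end{equation}
Here $c\in\Lambda^\times$, $\lambda_0\in X_*(T)$, and the $\alpha_j$ are roots of $G$ that are not roots of $H$. Granting this, take $\theta=\zeta_Gs$, so that $\zeta_H\theta=z$ and $\zeta_G\theta=s$. Lemma \ref{localization} gives
\[
\varphi(z)(v^H)=c\,\lambda_0(\zeta_Gs)\prod_j\bigl(1-\alpha_j^\vee(s)\bigr)\cdot\nu_{I'}(s)\,\beta(v).
\]
The product is non-zero by the definition of $H$. This proves the proposition.

\emph{Step 2.} An $A$-fixed cycle of lattices has a multiweight, the tuple of its successive relative positions. The class $\theta\otimes v^H$ is supported on cycles of multiweight $\nu=(\nu_i)$. We compute the component of its image in a multiweight $\nu'$ by separating the legs.

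Let $\xi_0$ be a local equation of $x$ and choose distinct $e_i\in F$. For $k\gg0$ let $x_i$ be the zero of $\xi_i=\xi_0-p^ke_i$ near $x$. Put
\[
t=t_0\prod_i\nu_i'(\xi_i),\qquad d=\det\Bigl(t_0\prod_i\nu_i(\xi_i)\Bigr).
\]
This is a family over the profinite set $\{k\}\cup\{\infty\}$, with $t=t_0$ at $\infty$. The lifts of $(t,d)$ to $T_1$ near $t_0$ form a closed subspace of the base. The Tate stalks of $\mc S_V$ are constant along a family of fixed cycles, by hyperbolic localization. So the $\nu'$-component at $\infty$ can be computed at any large finite $k$.

For finite $k$ the legs are distinct, and every fixed cycle for $t$ has multiweight $\nu'$. If $\nu'\neq\nu$, the extension of $\theta\otimes v^H$ therefore vanishes in Tate cohomology, and so does its image.

\emph{Step 3.} Take $\nu'=\nu$. Each $\alpha(t)$ is a non-constant rational function of $p^{-k}\xi_0$. For general $t_0$, the zeros of the functions $\alpha(t)-1$ with $\alpha>0$ are simple and distinct. The fixed lattices are indexed by a copy of $X_*(T)$ at each point of $\mf d+\sum x_i$. Our class is the product of the functions $\theta$ on these copies. By the uniqueness in Proposition \ref{extension}, the correspondence is also a product over these points.

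At a leg it is a bijection, which translates $X_*(T)$. Consider a zero of $\alpha(t)-1$ with $\alpha$ a root of $H$. The adjoint quotient stacks of $H$ and of $G$ are there \'etale locally that of their common rank one Levi subgroup. The two Steinberg sections become regular sections, hence are locally conjugate. So $\ov{\mc Z}$ is again the graph of a bijection, which translates $X_*(T)$.

There remain the $r$ points of $\mf r$. At such a point $\ov{\mc Z}$ is the bundle of selected projective lines. It is smooth, and $\ms q$ is locally a closed immersion. The class \eqref{class} is an isomorphism generically, hence everywhere. Each line has two $A$-fixed points, which differ by $\alpha^\vee$. Near either of them, the branch of $\ov{\mc Z}$ contains the whole $A$-fixed locus of $\mc N_{G,N}$, on which $\gamma$ lies in $T$. So $A$ acts freely on the complement of the branch, and the Gysin class restricts to a unit in Tate cohomology. Up to translation, the factor at this point is therefore $c_0+c_1\alpha^\vee(\theta)$ with $c_0,c_1\in\Lambda^\times$.

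Finally, consider the sum of the Gysin classes over all $H$-lattices. It is the pullback of the class of the diagonal in $\Div^2$. Indeed the two classes have the same support and agree where $\gamma$ is regular, which is outside codimension two. This pullback has zero stalks, also $A$-equivariantly, since $A$ acts trivially on $\Div^2$. So $c_0+c_1=0$, and \eqref{euler} follows.
\end{proof}

\section{Proof of the main theorems}

Fix a faithful representation $V_0$ of $\wh G$, with weights $\omega_1,\dots,\omega_N$. Fix $w\in W_F$, and conjugate $\phi$ in $\wh H$ so that $\phi(w)\in\wh T$.

\begin{lemma}\label{legs}
There are very regular coweights $\nu_i$, indexed by $I=I_1\sqcup\dots\sqcup I_N$, and $\wh G$-maps $p_j:\bigotimes_{i\in I_j}V_i\to V_0$ with the following property. The images of the products of extremal vectors of weights $\nu_i$ form a basis of $V_0$, of weights $\omega_j$.
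\end{lemma}

\begin{proof}
Choose a finite Weyl-stable set $\Sigma$ of very regular coweights that generates $X_*(T)$. Consider the tuple of extremal vectors $(v_\nu)_{\nu\in\Sigma}$. Its stabilizer lies in every Borel subgroup containing $\wh T$, and is killed by $\Sigma$, so it is trivial. Its orbit is closed by the Kempf--Ness criterion, because $\sum_\Sigma\nu=0$. Hence every vector of $V_0$ is the value at this tuple of an equivariant polynomial map, which we may take to have no constant term. Polarize its multihomogeneous components.
\end{proof}

We have $\sum\nu_i=\sum\omega_j=0$. Lift the $\nu_i$ to $X_*(T_1)$ with sum zero, and let $\mu_i$ be their $H$-dominant conjugates. Put $\beta=\det\circ\bigotimes p_j$, so that $\beta(v)\neq0$.

Write $\sum_b\Theta_b=\sum c'_\pi\pi$. In characteristic zero, the class $[\pi]$ in the cocenter is an eigenvector for the Bernstein center, and its elliptic orbital integrals give the character of $\pi$ \cite{SS}. Let $f\in\mc H_G(\one)$ be the reduction of $\sum c'_\pi[\pi]$ modulo a large prime. Then $f$ is finite, and $O(f,\gamma)=\Theta_b(\gamma)$.

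\begin{proposition}\label{eigen}
For all large $\ell$ and for $k\in\{0,1\}$, we have
\[
\tr(\sigma^kw\mid V_0)\,f=\tr\bigl(s^k\,\eta\phi(w)\mid V_0\bigr)\,f.
\]
\end{proposition}

\begin{proof}
Propositions \ref{lifting} and \ref{extension} give maps of sheaves on $X^\circ$,
\[
\mc L\to R^0(\mc A^\heartsuit\to X^\circ)_!\,\mc K_H\xrightarrow{(1,Z)}\mc H_H(\mc J_{\mu_\bullet})\oplus\mc H_G(V).
\]
The image $\mc R$ is a local system of finite rank. Connected \'etale covers of $X^I$ remain connected over $X^\circ$, so $\mc R$ is a finite-dimensional $W_F^I$-subrepresentation. For $(h,u)\in\mc R$, the restrictions of $u$ and $Zh$ to $\mc A^\heartsuit$ agree on all fibers over $X^\circ$. So by Lemma \ref{specialization} we may replace $Zh$ by $u$ in Proposition \ref{diagonal}.

Choose $(h,u)\in\mc R$ such that $h$ maps to $\cl(v^H)$. Then
\[
O(\beta u,\gamma)=C\beta(v)\,O(f,\gamma).
\]
Let $w_j$ denote $w$ acting at all the legs in $I_j$. By Lemma \ref{cramer},
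\begin{equation}\label{last}
\tr(\sigma^kw\mid V_0)\,\beta u=\sum_j\beta\,\sigma_{I_j}^kw_ju.
\end{equation}
The same lemma, with $k=0$ and powers of $\Fr$ in place of $w$, shows that $\beta u$ is finite. So $\beta u=C\beta(v)f$ by Lemma \ref{finite}.

The pair $(w_jh,w_ju)$ lies in $\mc R$, and $w_jh$ maps to $\omega_j(\phi(w))\cl(v^H)$. By Proposition \ref{diagonal}, the right side of \eqref{last} has elliptic orbital integrals
\[
C\beta(v)\sum_j\omega_j\bigl(s^k\phi(w)\bigr)\,O(f,\gamma).
\]
So the two sides of the proposition have the same elliptic orbital integrals. Both are finite, since Hecke operators commute with excursion operators. Lemma \ref{finite} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mf z$ be the excursion operator $\tr(w\mid V_0)$ in the Bernstein center of $G_b(F)$, and put $\mf z_0=\tr(\eta\phi(w)\mid V_0)$. For elliptic $\gamma$, the value of $(\mf z-\mf z_0)\Theta_b$ at $\gamma$ is an algebraic number independent of $\ell$. By Proposition \ref{eigen} it vanishes modulo almost all primes, so it is zero.

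By \cite{Art}, $\Theta_b$ lies in the span of the elliptic tempered characters. That span is stable under the Bernstein center, and restriction to the elliptic set is injective on it. So $\mf z\Theta_b=\mf z_0\Theta_b$. Thus
\[
\tr(\phi_\pi(w)\mid V_0)=\tr(\eta\phi(w)\mid V_0)
\]
for each constituent $\pi$. Every representation of $\wh G$ is a difference of two faithful ones, and both elements are semisimple. So they are conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averaging}]
We may assume that $V$ is faithful. Apply Theorem \ref{main} to the adjoint representation. It shows that each $\phi_\pi$ is supercuspidal, and it has the same kernel as $\phi$. So $T_V\pi$ is a finite sum of supercuspidal representations $\pi'$, with graded multiplicity spaces $M_{\pi'\pi}$ \cite[X.2]{FS}. We must show that the numbers
\[
\sum_\pi c'_\pi\,\tr(w\mid M_{\pi'\pi})-c'_{\pi'}\,\tr(s\,\eta\phi(w)\mid V)
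\]
vanish. For large $\ell$ they vanish modulo $\ell$, by Proposition \ref{eigen} with $k=1$. Here we use that at a banal prime distinct supercuspidal representations have distinct irreducible projective reductions.

The matrices of total dimensions of the multiplicity spaces form a representation of the representation ring of $S_{\phi_\pi}$, in which duality is transposition. So $\dim M_{\pi'\pi}\le\dim V$. The eigenvalues of $w$ are roots of unity of order dividing $|\phi(W_F)|$. Our numbers therefore lie in a finite set independent of $\ell$, and they vanish once $\ell$ is large. Finally,
\[
\tr(s\,\eta\phi(w)\mid V)=\sum_\rho\frac{\tr(s\mid V_\rho)}{\dim\rho}\,\tr\rho(w).\qedhere
\]
\end{proof}

\appendix

\section{The boundary of the generic locus}

In algebraic geometry a boundary has smaller dimension. The space $\mc Z_N$ is not algebraic, because the points of $\mf d$ have different untilts. We show that every degeneration in it is nevertheless modeled by an algebraic one.

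\begin{proposition}\label{boundary}
Let $m=\dim\mc Z_N^\circ$. Over any algebraically closed perfectoid field, every point of $\ov{\mc Z}_N\setminus\mc Z_N^\circ$ has topological transcendence degree at most $m-1$.
\end{proposition}

After trivializing all bundles and factoring the divisors, a point of $\mc Z$ is a finite tuple in $B^+$ satisfying polynomial equations over $F$. The same equations make sense for the completion of the affine line along a divisor. They define an algebraic space $\mc Z_N^{\mathrm{alg}}$ of finite type over $F$. Its generic locus has the description given in \S6.1, so it has dimension $m$. Let $\ov{\mc Z}{}^{\mathrm{alg}}$ be the Zariski closure of that locus. We allow all degrees and all subsets of the legs. These spaces then factor over disjoint divisors, and their dimensions add.

Consider a solution of the equations in a finite product of complete discrete valuation rings over $F$. Call it \emph{good} if the following holds. For every algebraically closed field $K$, and every $F$-algebra map from one factor to $K[[t]]$ that takes a uniformizer to a uniformizer, the image lies in $\ov{\mc Z}{}^{\mathrm{alg}}(K)$. Generic points are good.

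\begin{lemma}
Every rank one point of $\ov{\mc Z}$ is the image of a good geometric point.
\end{lemma}

\begin{proof}
Pass to an affinoid perfectoid cover on which $\xi=\prod\xi_i$, with each $\xi_i$ primitive of degree one. The given point is then the limit, along an ultrafilter, of generic points with values in algebraically closed fields $C_k$.

Let ${}^*\mc O_F$ be the ultrapower of $\mc O_F$. The ring ${}^*\mc O_F[1/p]$ is a valuation ring containing $F$. For a localization $\mc V$ of a quotient of it by a prime, put
\[
R_{\mc V}=\varprojlim_M\Bigl(\prod\nolimits_{\mathrm{ult}}W_{\mc O_F}(\mc O_{C_k})/\xi^M\Bigr)\otimes_{{}^*\mc O_F}\mc V.
\]
The $\xi_i$ are non-zero-divisors, and each $R_{\mc V}/\xi_i$ is a valuation ring dominating $\mc V$. Our family gives compatible solutions in all the $R_{\mc V}$. When $\mc V$ is the fraction field, the solution is generic. When $\mc V$ is the residue field, $R_{\mc V}$ is the ring $B^+$ of a geometric point above the given one.

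Join these two fields by a finite chain of specializations. Choose the chain so that in each step either no two of the points $\xi_i$ collide, or $\mc V$ has rank one. It suffices to show that one step preserves goodness.

Let $R$ be a local factor of $R_{\mc V}$, and suppose $\xi_1$ is not a unit in it. Put $\mc O=R/\xi_1$. Suppose we are given a map from the special fiber of $R$ to $K[[t]]$ as in the definition. Choose a maximally complete extension $\mc O'$ of $\mc O$, with the same value group and with residue field $K$.

We lift the given map to $R\to\mc O'[[t]]$, one power of $t$ at a time, sending $\xi_1$ to $t$ times a unit. The obstructions lie in $\mathrm{Ext}^1_{\mc O'}(L_{\mc O/F}\otimes\mc O',\mf m')$, where $\mf m'$ is the maximal ideal. By Zariski's local uniformization, $\mc O$ is a filtered union of smooth $F$-algebras. So $L_{\mc O/F}$ is a flat module. The module $\mf m'$ is linearly compact, hence pure injective. The obstruction group therefore vanishes.

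By Weierstrass preparation, each non-unit $\xi_i$ maps to $t-z_i$ times a unit, with $z_i\in\mf m'$. We have $z_i=0$ exactly when $\xi_i$ and $\xi_1$ define the same point of the generic fiber. Otherwise the rank is one, and the local map $R/\xi_i\to\mc O'$ is injective because it does not kill the non-unit $\xi_1$. So we obtain an $\mc O'$-point of $\mc Z_N^{\mathrm{alg}}$. The factors of its generic fiber are images of the good solution, so that fiber lies in $\ov{\mc Z}{}^{\mathrm{alg}}$. Hence its special fiber does too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boundary}]
Add trivializations and truncate modulo a high power of $\xi$. This replaces $\mc Z_N$ and $\mc Z_N^{\mathrm{alg}}$ by smooth covers of the same relative dimension. So we may assume that a point consists of its divisor and a finite tuple of truncated elements of $B^+$.

Take a good point that is not generic, and treat the points of its support one at a time. The position of such a point contributes at most $1$ to the transcendence degree. Let $C_0$ be the complete algebraically closed field obtained so far. Choose an abstract coefficient field $C_0^\sharp\to B_{\mathrm{dR}}^+(C_0)$ over $F$, and a uniformizer.

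Define $C_{j+1}$ inductively as the completed algebraic closure of the field generated over $C_j$ by the $j$th coefficients of the tuple. At each step extend the coefficient field to $C_{j+1}^\sharp$, which is possible in characteristic zero. This makes the next coefficients well defined. After finitely many steps the tuple is defined over $C_j$. The topological transcendence degree of $C_j/C_0$ is at most the algebraic transcendence degree of all the coefficients over $C_0^\sharp$, by additivity in towers.

By goodness, these coefficients give a point of $\ov{\mc Z}{}^{\mathrm{alg}}$ supported at the origin. Let $m'$ be the dimension of the generic locus for this factor. Translations act on the algebraic model. So the locus supported at the origin has dimension at most $m'-1$, and its non-generic part has dimension at most $m'-2$. Including its position, the factor thus contributes at most $m'$, and at most $m'-1$ if it is not generic. The $m'$ add up to $m$, and at least one factor is not generic.
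\end{proof}

\end{document}
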